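\documentclass{amsart}
\usepackage{amssymb}

\newcommand\Z{\mathbb{Z}}
\newcommand\ve{\mathbf{e}}
\newcommand\eps{\varepsilon}
\newcommand\Ot{\widetilde{O}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title[Factors of nearly logarithmic degree]{Decomposing complete graphs into factors\\ of nearly logarithmic degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given regular graphs on $n$ vertices whose degrees sum to $n-1$, we ask how small the degrees must be to guarantee that the graphs decompose $K_n$. We show that degrees up to $c\log n/\log\log n$ always suffice, while degrees $(2+o(1))\log n$ do not. This is a nearly optimal form of a conjecture of Glock, Joos, Kim, K\"uhn and Osthus, who proposed the case of bounded degree. For packings that may leave a fixed proportion of the edges uncovered, we determine the largest admissible maximum degree up to a constant factor: it has order $\log n$. The proofs adapt a method for signed decompositions, in which degrees are balanced first and the remaining error is removed along alternating $4$-cycles.
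\end{abstract}

\maketitle

\section{Introduction}

Given graphs $G_1,\dots,G_t$ on $n$ vertices, consider placing a copy of each on the same vertex set. The graphs \emph{pack} into a graph $H$ if the copies can be made edge-disjoint subgraphs of $H$, and they \emph{decompose} $H$ if in addition every edge of $H$ is used. When the $G_i$ are regular, an obvious necessary condition for decomposing $K_n$ is that their degrees sum to $n-1$. Let $\Delta^*(n)$ be the largest $\Delta<n$ such that this condition is sufficient for all regular graphs of degree at most $\Delta$. Our problem is to find the growth rate of $\Delta^*(n)$.

When the $G_i$ are copies of one $2$-regular graph, this is the setting of the Oberwolfach problem, solved for large $n$ by Glock, Joos, Kim, K\"uhn and Osthus \cite{GJKKO}. Keevash and Staden \cite{KS} allowed an arbitrary list of $2$-factors, so that $\Delta^*(n)\ge 2$ for large $n$; a minimum degree version has just appeared in \cite{KMO}. It is conjectured in \cite{GJKKO} that $\Delta^*(n)\to\infty$. Ehard and Joos \cite{EJ} obtained the required decompositions when linearly many of the $G_i$ have linearly many vertices in components of bounded order. To our knowledge, no published result gives even $\Delta^*(n)\ge 3$. We determine $\Delta^*(n)$ up to a factor of order $\log\log n$.

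\begin{thm}
\label{thm:exact}
There is a constant $c>0$ such that, for all large $n$,
$$\frac{c\log n}{\log\log n}\le \Delta^*(n)\le (2+o(1))\log n.$$
\end{thm}

There is a parallel question for packings that may miss a small proportion of the edges, where regularity is not needed. Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} found such packings for graphs of bounded degree. Allen, B\"ottcher, Hladk\'y and Piguet \cite{ABHP} allowed large maximum degree but bounded degeneracy, so that the average degree is still bounded. For this question we obtain the right order of magnitude.

\begin{thm}
\label{thm:approx}
Let $n$ be large and $1/\log n\le\eps\le 1/2$. Any graphs of order at most $n$, with at most $(1-\eps)\binom n2$ edges in total and maximum degree at most
$$\frac{\log n}{400\log(1/\eps)},$$
pack into $K_n$. The statement is false for maximum degree $7\log n$.
\end{thm}

Our starting point is the work of del Valle and Dukes \cite{dVD} on signed decompositions, in which copies of a graph $G$ may have arbitrary integer coefficients. They first balance a small amount of data at each vertex. They then remove the remaining error with the `pods' $G-G^\sigma-G^\tau+G^{\sigma\tau}$, where $\sigma,\tau$ are disjoint transpositions; see also \cite{GJ,WW}. However large $G$ may be, a pod is supported on a single $4$-cycle. We use this idea twice without negative coefficients. In Section~\ref{sec:approx}, a pod becomes a correlation between two random transpositions, and this makes a random copy of $G$ cover all edges with exactly equal probability. In Section~\ref{sec:exact}, a sparse set of pods cuts a global degree condition into many small local ones, each of which can be met by permuting a few vertices in a few copies.

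The paper is organized as follows. Section~\ref{sec:prelim} collects notation and proves the negative parts of both theorems. Section~\ref{sec:approx} treats packings and proves Theorem~\ref{thm:approx}. Section~\ref{sec:exact} builds an absorber for the uncovered edges and proves a stronger form of Theorem~\ref{thm:exact}. Section~\ref{sec:conclusion} compares the results with earlier ones and discusses the remaining gap.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and standard tools}

Throughout, $n$ is large, $V=[n]$, logarithms are natural, and
$$\ell=\lceil\log n\rceil.$$
Implied constants are absolute, and $\Ot(x)$ denotes a quantity at most $\ell^Cx$ for an absolute constant $C$. An event is \emph{negligible} if it has probability $\exp(-n^{\Omega(1)})$. A union of $n^{O(\ell)}$ negligible events is negligible.

We identify a graph with its vector of edge multiplicities, so that graphs can be added and subtracted. For a bijection $\phi:V(G)\to V$, the resulting copy of $G$ is $G^\phi$. The complement of $H$ is $\overline H$. The set of common neighbours of $S$ in a graph $R$ is $N_R(S)$.

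We use Chernoff bounds for hypergeometric variables and Azuma's inequality: a martingale with $k$ steps, each of size at most $b$, moves by more than $\lambda b\sqrt k$ with probability at most $2e^{-\lambda^2/2}$; see \cite{JLR}. By the Hajnal--Szemer\'edi theorem \cite{HS}, a graph of maximum degree less than $k$ has a proper $k$-colouring whose class sizes differ by at most one. The following facts can be found in \cite{Schrijver}.
\begin{enumerate}
\item (K\H{o}nig) A bipartite graph of maximum degree $k$ is a sum of $k$ matchings.
\item (Birkhoff) If a nonnegative matrix $(\pi_x(v))$ has row sums $1$ and column sums at most $1$, there is a random injection sending each $x$ to $v$ with probability $\pi_x(v)$.
\item (Flows) Let the edges of a multigraph have integer capacities, usable in either direction. Integer demands with sum zero are met by an integer flow, provided the demand of each vertex set is at most the capacity of its cut. Also, a real circulation can be turned into an integer one by rounding each entry up or down.
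\end{enumerate}

\subsection{Extending a partial copy}

The exchange argument of Sauer and Spencer \cite{SS} lets us complete a partial copy while avoiding a sparse graph.

\begin{lemma}
\label{lem:extend}
Let $G$ have order $n$ and maximum degree at most $\ell$, and let $F$ be a graph on $V$ of maximum degree at most $n/(4\ell)$. Let $P\subseteq V(G)$ with $|P|\le n/4$. Every injection $P\to V$ extends to a bijection that sends no edge with an end outside $P$ to an edge of $F$.
\end{lemma}

\begin{proof}
Take an extension $\phi$ with the fewest offending edges, and suppose $x\notin P$ lies on one. At most $n/4$ vertices $y$ have $\phi(y)$ adjacent in $F$ to the image of a neighbour of $x$. At most $n/4$ have a neighbour whose image is adjacent in $F$ to $\phi(x)$. So some $y\notin P$, neither equal nor adjacent to $x$, has neither property. Exchanging the images of $x$ and $y$ leaves no offending edge at either vertex, a contradiction.
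\end{proof}

\subsection{A counting obstruction}

The negative statements come from a standard comparison: for large degrees there are more lists of graphs than there are packings.

\begin{prop}
\label{prop:count}
Let $r=\Theta(\log n)$ be even, and let $tr=\rho(n-1)$ with $1/3\le\rho\le1$. If every list of $t$ $r$-regular graphs of order $n$ packs into $K_n$, then
$$\frac{2\log n}{r}\ge 1+\frac{1-\rho}{\rho}\log(1-\rho)-o(1),$$
where $0\log 0=0$.
\end{prop}

\begin{proof}
By McKay's formula \cite{McKay}, valid for $r=o(n^{1/3})$, the number of $r$-regular graphs on $V$ is
$$\frac{(rn)!\,e^{-(r^2-1)/4+o(1)}}{(rn/2)!\,2^{rn/2}(r!)^n}
=\exp\left(\frac{rn}{2}\Big(\log\frac nr+1-o(1)\Big)\right).$$
Put $N=\binom n2$, so that $trn/2=\rho N$. A list that packs is determined by the set of edges used, a $t$-colouring of that set, and $t$ permutations. Hence
$$\exp\Big(\rho N\big(\log\tfrac nr+1-o(1)\big)\Big)\le\binom{N}{\rho N}t^{\rho N}(n!)^t.$$
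Take logarithms, and use $\log\binom{N}{\rho N}\le -N(\rho\log\rho+(1-\rho)\log(1-\rho))$, $t\le\rho n/r$ and $t\log n!\le (2\rho N/r)\log n$.
\end{proof}

With $t=\lfloor (n-1)/r\rfloor$, some list fails to pack once $r>(2+o(1))\log n$. Adding a regular graph of degree $n-1-tr$ to the list gives the upper bound in Theorem~\ref{thm:exact}. With $t=\lfloor (n-1)/(2r)\rfloor$, we get the last statement of Theorem~\ref{thm:approx}, since $2/(1-\log 2)<7$.

\section{The approximate case}
\label{sec:approx}

In this section we remove random copies one after another, as in \cite{ABHP}. To let the degrees grow, we must keep errors from compounding, both within one copy and between copies. Put
$$\theta=\ell^{-10},\qquad \eta=\theta^2.$$
Let $\Delta$ be an integer with $1\le\Delta\le\ell$. Call $p\in(0,1]$ \emph{admissible} if $p^{-2\Delta}\le n^{1/100}$. A graph $R$ on $V$ is $(\xi,p,\Delta)$-\emph{typical} if $|N_R(S)|=(1\pm\xi)p^{|S|}n$ whenever $|S|\le6\Delta$.

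\subsection{One random copy}

We embed a graph through a sequence of matchings, keeping a buffer for the end, in the tradition of \cite{AF,KSS,RR}. Each step but the last is given a little spare room. This allows its probabilities to be exactly uniform on the available positions.

\begin{lemma}
\label{lem:one}
Let $R$ be $(\eta,p,\Delta)$-typical with $p$ admissible, and let $G$ have order $n$ and maximum degree at most $D=2\Delta$. There are a set $B$ of at most $\theta n$ vertices of $G$ and a random bijection $\phi$ with $G^\phi\subseteq R$ such that the following holds. If $F$ is a connected induced subgraph of $G$ with $k\le4$ vertices, and $\psi$ is an embedding of $F$ in $R$, then
$$\Pr(\phi\text{ extends }\psi)=\kappa\,p^{-e(F)}n^{-k},$$
where $\kappa=O(1)$ in all cases, and $\kappa=1\pm\theta$ if $F$ avoids $B$.
\end{lemma}

\begin{proof}
\emph{Batches.}
Apply the Hajnal--Szemer\'edi theorem to the fifth power of $G$, with $2D^5+1$ colours. Vertices of the same colour are then at distance at least $6$, and any two colour classes are joined by a matching. Let $B$ consist of $\lfloor\theta n\rfloor$ vertices of one colour. At least $n/\ell^6$ vertices of each colour remain. Split them at random into \emph{batches} of size $m=\lfloor\sqrt n\rfloor$, with at most one short batch per colour. Given one batch, the number of edges to a batch of another colour is hypergeometric with mean at most $\ell^6$. So we may fix batches $X_1,\dots,X_b$, where $b\le2\sqrt n$, with at most $\ell^7$ edges between any two. Put $X_{b+1}=B$. For $x\in X_j$, let $N^-(x)$ be its set of neighbours in $X_1\cup\dots\cup X_{j-1}$.

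\emph{The process.}
Choose disjoint sets $V_1,\dots,V_b\subseteq V$ of size $m'=\lfloor(1+\theta/2)m\rfloor$ uniformly at random. They fit, and they miss at most $\theta n$ vertices. Abort unless
\begin{equation}
\label{eq:parts}
|N_R(S)\cap V_j|=(1\pm2\eta)p^{|S|}m'\qquad(|S|\le3D,\ j\le b).
\end{equation}
At step $j$ we embed $X_j$. For $x\in X_j$, put $w_x(v)=p^{-|N^-(x)|}$ if $v\in N_R(\phi(N^-(x)))$, and $w_x(v)=0$ otherwise. Abort unless every vertex $v$ that is still unused satisfies
\begin{equation}
\label{eq:columns}
\sum_{x\in X_j}w_x(v)=|X_j|\pm\ell^2\eta\max(m,|X_j|).
\end{equation}
For $j\le b$, let $\pi_x$ be the uniform distribution on $\{v\in V_j:w_x(v)>0\}$. By \eqref{eq:parts}, we have $\pi_x(v)=(1\pm3\eta)w_x(v)/m'$ on $V_j$. By \eqref{eq:columns}, each column sum $\sum_x\pi_x(v)$ with $v\in V_j$ is at most $1$, and is at least $1-\theta$ unless $X_j$ is short. We embed $X_j$ by the random injection that Birkhoff's theorem provides. Given the earlier steps, \eqref{eq:parts} shows that
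\begin{equation}
\label{eq:key}
\Pr(\phi(x)\in N_R(S))=(1\pm5\eta)p^{|S|}
\end{equation}
whenever $|S|\le2D$ and $S$ is disjoint from $\phi(N^-(x))$.

Let $U$ be the set of unused vertices after step $b$, so that $|U|=|B|$. Abort unless
\begin{equation}
\label{eq:rest}
|N_R(S)\cap U|=(1\pm8\theta)p^{|S|}|B|\qquad(|S|\le2D).
\end{equation}
For $x\in B$ and $v\in U$, put $\pi^0_x(v)=w_x(v)/\sum_{y\in B}w_y(v)$. The column sums are $1$. By \eqref{eq:columns} and \eqref{eq:rest}, the row sums are $1+\delta_x$, where $\delta_x=O(\theta)$ and $\sum_x\delta_x=0$. Define
$$\pi_x(v)=\pi^0_x(v)-\sum_{y\in B\setminus\{x\}}\frac{\delta_x-\delta_y}{|B|}\cdot\frac{w_x(v)w_y(v)}{\sum_{u\in U}w_x(u)w_y(u)}.$$
All row and column sums are now $1$. Distinct vertices of $B$ have disjoint neighbourhoods, so each sum over $U$ is $(1+O(\theta))|B|$. With \eqref{eq:columns}, this gives $\pi_x(v)=(1+O(\theta))w_x(v)/|B|$, which is nonnegative. We embed $B$ by Birkhoff's theorem as before.

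\emph{Aborting is negligible.}
For \eqref{eq:parts}, this follows from Chernoff's bound. For \eqref{eq:columns}, fix $j$ and $v$. The weight $w_x(v)$ is a product, over $y\in N^-(x)$, of the indicator of $\phi(y)v\in R$ divided by $p$. Divide instead by the conditional probability of this event at the step where $y$ is embedded. By \eqref{eq:key}, the product changes by a factor $1+O(\ell\eta)$. The sum over $x\in X_j$ of the partial products is now a martingale starting at $|X_j|$, which we stop once $v$ is used or the process aborts. Its steps are $O(\ell^7p^{-D})$ if $j\le b$, and $O(mp^{-D})$ if $j=b+1$. Outside a negligible event it moves by at most $n^{0.3}$ or $n^{0.8}$, respectively. This gives \eqref{eq:columns}.

For \eqref{eq:rest}, fix $S$. Then \eqref{eq:key} applies to all but at most $2D^2$ of the vertices outside $B$. By Azuma's inequality with steps of size $m$, the number of them placed in $N_R(S)$ is $(1\pm6\eta)p^{|S|}(n-|B|)$ outside a negligible event. Subtract this from $|N_R(S)|$ and recall that $\eta=\theta^2$.

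We let $\phi$ be the outcome conditioned on not aborting. Negligible events do not affect the claimed estimates, and we ignore them from now on.

\emph{The probabilities.}
Let $Y$ be the set of vertices outside $F$ that lie in $N^-(x)$ for some $x\in F$. For $y\in Y$, put $S_y=\{\psi(x):x\in F,\ y\in N^-(x)\}$. Any two vertices of $F\cup Y$ are at distance at most $5$, so they are embedded at different steps.

Suppose $F$ avoids $B$. For $\phi$ to extend $\psi$, each $\psi(x)$ must lie in the set $V_j$ offered to $x$. This has probability $(1+O(1/n))(m'/n)^k$. We then require, in order of embedding, that $\phi(y)\in N_R(S_y)$ for $y\in Y$ and that $\phi(x)=\psi(x)$ for $x\in F$. Given any history that meets the earlier requirements, these have probabilities $(1\pm5\eta)p^{|S_y|}$ and $(1\pm3\eta)p^{-|N^-(x)|}/m'$. Since
$$\sum_{x\in F}|N^-(x)|-\sum_{y\in Y}|S_y|=e(F),$$
multiplying gives $\kappa=1+O(\ell\eta)$.

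Otherwise $F$ contains exactly one vertex $x_0$ of $B$. We make the same calculation with the further requirement that $\psi(x_0)$ stay unused until the last step. This ensures that \eqref{eq:key} still applies to each $S_y$. The factor for $x_0$ is now $O(p^{-|N^-(x_0)|}/|B|)$. Given the sets containing the other $\psi(x)$, with probability $1-O(\theta)$ the vertex $\psi(x_0)$ lies in some $V_j$ for which $X_j$ is not short and avoids $F\cup Y$. In that case it survives step $j$ with conditional probability at most $\theta$. We therefore gain a factor $O(\theta)$, and $O(\theta)/|B|=O(1/n)$.
\end{proof}

Two consequences follow by summing over the edges, and over the two-edge paths, of $G$.
\begin{enumerate}
\item[(P1)] If the edges of $G$ carry weights in $[0,1]$ with total $e$, then the expected weight that $\phi$ places on any edge of $R$ is $(2e/n\pm\ell^{-8})/(pn)$.
\item[(P2)] Two adjacent edges of $R$ both lie in $G^\phi$ with probability at most $n^{-3/2}$.
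\end{enumerate}

\subsection{Balancing with pods}

For regular graphs, the error in (P1) can be removed entirely. Corrections by signed local gadgets are used for cliques in \cite{BKLMO,GKLO}; pods make them available for spanning graphs.

Call a real weighting of the edges of $R$ \emph{balanced} if it sums to zero at each vertex. For a labelled $4$-cycle $Q=(u,v,u',v')$, write $Q^*=uv-vu'+u'v'-v'u$. We use $\|\cdot\|$ for the maximum norm.

\begin{lemma}
\label{lem:cycles}
Let $R$ be $(\eta,p,\Delta)$-typical with $p$ admissible. Every balanced weighting $z$ equals $\sum_Qc_QQ^*$, summed over the labelled $4$-cycles of $R$, with $c_Q=O(\|z\|/(p^3n^2))$.
\end{lemma}

\begin{proof}
Define $\mathsf Tz=(8p^3n^2)^{-1}\sum_Q\langle z,Q^*\rangle Q^*$, which is again balanced. Degenerate closed walks have $Q^*=0$, so
$$(\mathsf Tz)(uv)=\frac1{p^3n^2}\sum\big(z(uv)-z(vu')+z(u'v')-z(v'u)\big),$$
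summed over all walks $v,u',v',u$ in $R$. The first term contributes $(1+O(\eta))z(uv)$. Each neighbour $u'\ne u$ of $v$ lies on $(1\pm\eta)p^2n$ of the walks, and $z$ sums to zero at $v$. So the second term contributes $O(\eta\|z\|)$, as does the fourth. Let $\mathsf Sz$ denote the contribution of the third term. Then $\|\mathsf S\|\le2$, and $\mathsf E=\mathsf T-\mathsf I$ satisfies $\mathsf Ez=\mathsf Sz+O(\eta\|z\|)$ for balanced $z$.

Next,
$$(\mathsf S^2z)(uv)=\frac{1}{p^6n^4}\sum_{(a,b)}z(ab)\,\nu(a,b),$$
where the sum is over ordered edges, and $\nu(a,b)$ counts the ordered edges from $N_R(\{u,a\})$ to $N_R(\{v,b\})$. Typicality gives $\nu(a,b)=(1+O(\eta))p^5n^2$, except for the at most $2n$ pairs with $a=u$ or $b=v$. As $z$ has total zero, $\|\mathsf S^2z\|=O(\eta\|z\|)$.

Thus $\|\mathsf E\|=O(1)$ and $\|\mathsf E^2\|=O(\eta)$ on balanced weightings. There $\mathsf T$ has the inverse $(\mathsf I-\mathsf E)(\mathsf I-\mathsf E^2)^{-1}$, of norm $O(1)$. Take $c_Q=\langle\mathsf T^{-1}z,Q^*\rangle/(8p^3n^2)$.
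\end{proof}

\begin{prop}
\label{prop:uniform}
Let $R$ be $pn$-regular and $(\eta,p,\Delta)$-typical with $p$ admissible. Let $G$ be $r$-regular of order $n$, with $1\le r\le\Delta$. There is a random copy of $G$ in $R$ that contains each edge with probability exactly $r/(pn)$, and any two adjacent edges with probability at most $n^{-3/2}$.
\end{prop}

\begin{proof}
Greedily choose an induced matching in $G$ with at least $n/(4r)$ edges. Form from it at least $n/(9\ell)$ disjoint pairs of edges $x_jy_j$, $x_j'y_j'$, and put $\sigma_j=(x_j\,x_j')$ and $\tau_j=(y_j\,y_j')$. Let $G^+$ be the union of the images of $G$ under the group these transpositions generate. It has maximum degree at most $2r$, and $Q_j=(x_j,y_j,x_j',y_j')$ is an induced $4$-cycle in it. Embed $G^+$ by a random $\phi$ from Lemma~\ref{lem:one}. Applying any of the transpositions to $G$, and then $\phi$, gives a copy of $G$ in $R$. The bound for adjacent edges holds by (P2), however the transpositions are chosen.

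First apply each transposition independently with probability $1/2$. The expected copy is $(r/(pn))R+z$, where $\|z\|\le\ell^{-8}/(pn)$ by (P1). Since $G$ and $R$ are regular, $z$ is balanced. Write $z=\sum c_QQ^*$ as in Lemma~\ref{lem:cycles}. At least $n/(10\ell)$ of the $Q_j$ avoid $B$, so
$$\mu_Q:=\sum_j\Pr(\phi(Q_j)=Q)\ge\frac1{20\ell p^4n^3}.$$
Hence $\beta_Q=-2c_Q/\mu_Q$ is $O(\ell^{-7})$.

Now, given $\phi$, put $\beta=\beta_{\phi(Q_j)}$. Apply $\mathrm{id}$ or $\sigma_j\tau_j$ with probability $(1+\beta)/4$ each, and $\sigma_j$ or $\tau_j$ with probability $(1-\beta)/4$ each. Every transposition is still applied with probability $1/2$. An edge outside the chosen pairs is moved by at most one transposition, so its expected contribution is unchanged. The expected contribution of the $j$th pair changes by the image under $\phi$ of
$$\tfrac\beta4\big(G-G^{\sigma_j}-G^{\tau_j}+G^{\sigma_j\tau_j}\big)=\tfrac\beta2Q_j^*.$$
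The total change in expectation is $\sum_Q\frac12\mu_Q\beta_QQ^*=-z$.
\end{proof}

\subsection{Removing copies in turn}

When all edges are deleted with the same probability, typicality is preserved with almost no loss.

\begin{lemma}
\label{lem:remove}
Let $t\le2n$, and let $p_0\ge\dots\ge p_t$ be admissible with $p_{i-1}-p_i\le2\ell/n$. Let $R_0$ be $(\xi,p_0,\Delta)$-typical, where $\xi\le\eta/2$. As long as $R_{i-1}$ is $(\eta,p_{i-1},\Delta)$-typical, form $R_i$ by deleting a random subgraph of maximum degree at most $2\ell$. Suppose that, given the past, this subgraph contains each edge with probability $1-p_i/p_{i-1}$, and any two adjacent edges with probability at most $2n^{-3/2}$. Then, with positive probability, the process reaches $R_t$, and $R_t$ is $(\xi+n^{-1/4},p_t,\Delta)$-typical.
\end{lemma}

\begin{proof}
Fix $S$ with $|S|=k\le6\Delta$. Put $Y_i=|N_{R_i}(S)|/p_i^k$, frozen if the process stops. With $a=1-p_i/p_{i-1}\le n^{-0.99}$, a common neighbour of $S$ survives step $i$ with probability
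$$1-ka+O(k^2n^{-3/2})=(1-a)^k\big(1+O(n^{-1.4})\big).$$
So $Y_i-Y_{i-1}$ has conditional mean $O(n^{-0.4})$. Also $|Y_i-Y_{i-1}|\le 2\ell kp_i^{-k}+O(nka)\le n^{0.04}$. By Azuma's inequality, outside a negligible event we have $Y_i=Y_0+O(n^{0.6})$ for all $i$ and $S$. In that case the process never stops early.
\end{proof}

Proposition~\ref{prop:uniform} supplies the required deletions in the regular case.

\begin{cor}
\label{cor:regular}
Let $R$ be $pn$-regular and $(\xi,p,\Delta)$-typical, with $\xi\le\eta/2$, and let $p'\le p$ be admissible. Any regular graphs of order $n$, with degrees at most $\Delta$ summing to $(p-p')n$, pack into $R$ so as to leave a $(\xi+n^{-1/4},p',\Delta)$-typical graph.
\end{cor}

For irregular graphs we equalize the probabilities by discarding a few edges, a device familiar from \cite{Kahn}.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $\Delta$ be the largest degree that occurs. Two graphs with at most $n/4$ edges each can be merged vertex-disjointly, after dropping isolated vertices. So we may assume there are $t\le2n$ graphs $G_i$, all of order $n$. Put $R_0=K_n$, $p_0=1$ and
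$$p_i=p_{i-1}-\big(2e(G_i)/n+\ell^{-8}\big)/n.$$
Then $p_t\ge\eps/2\ge\eps^2$, so every $p_i$ is admissible.

Fix a proper edge-colouring of $K_n$ with $n$ colours. At step $i$, delete a copy of $G_i$ given by Lemma~\ref{lem:one}. By (P1), it contains an edge $e$ with a probability $\pi_e$ between $a-1/(2n)$ and $a$, where $a=1-p_i/p_{i-1}$. Independently, choose a random colour, and delete each remaining edge $e$ of that colour with probability $n(a-\pi_e)/(1-\pi_e)$. Each edge is now deleted with probability exactly $a$. By (P2), two adjacent edges are both deleted with probability at most $n^{-3/2}+2a/n$. Lemma~\ref{lem:remove} shows that all the graphs can be placed. The last statement of the theorem was proved in Section~\ref{sec:prelim}.
\end{proof}

\section{Exact decompositions}
\label{sec:exact}

Here we set aside a few of the graphs, together with a sparse regular graph $\Gamma$, so that they decompose $\Gamma+L$ for every possible leftover $L$. We first treat leftovers inside a given sparse graph $X$, as is done by the omni-absorbers of Delcourt and Postle \cite{DP} for cliques. We then show how to move any leftover into $X$.

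\subsection{A sparse set of pods}

There is an absolute constant $D_0$ such that, for every $k$, some loopless multigraph $E_k$ on $[k]$ has maximum degree at most $D_0$ and at least $\min(|S|,k-|S|)$ edges leaving each set $S$. Indeed, one may repeat the edges of a bounded degree expander \cite{HLW}. Orient $E_k$ arbitrarily, and let $\partial$ be its signed vertex-edge incidence matrix. By the flow theorem, every $y\in\Z^k$ with sum zero equals $\partial f$ for an integer vector $f$ with $\|f\|\le\|y\|$.

If $\partial_e$ is the column of an edge $e$, then $\partial_e\partial_f^\top$ is an alternating $4$-cycle in matrix form. There are only $O(k^2)$ of these, yet they generate all integer matrices with vanishing line sums, and with small coefficients.

\begin{lemma}
\label{lem:pods}
If $Z\in\Z^{k\times k}$ has zero row and column sums and $\|Z\|\le M$ for an integer $M$, then $Z=\partial C\partial^\top$ for an integer matrix $C$ with $\|C\|\le2M$.
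\end{lemma}

\begin{proof}
Treating each column separately, write $Z=\partial\Phi$ with $\Phi$ integral and $\|\Phi\|\le M$. The sum $g$ of the columns of $\Phi$ satisfies $\partial g=0$ and $\|g\|\le kM$. Round $g/k$ to an integer circulation $g_1$. Then $\|g_1\|\le M$ and $\|g-g_1\|\le(k-1)M$. Continuing, we write $g$ as a sum of $k$ integer circulations of norm at most $M$. Subtract one from each column of $\Phi$. The result $\Phi'$ has $\partial\Phi'=Z$, zero row sums, and $\|\Phi'\|\le2M$. Treating each row separately gives $\Phi'=C\partial^\top$.
\end{proof}

\subsection{Local balancing}

A \emph{box} is a pair $(A,B)$ of disjoint sets of equal size. A \emph{matching of the box} is any perfect matching between $A$ and $B$. The next lemma reduces all graphs with given degrees to matchings of one fixed list of small boxes.

\begin{lemma}
\label{lem:boxes}
Let $\sqrt n\le m\le n/\ell^3$ be an integer. Let $X$ be a graph on $V$ of maximum degree at most $m^2/n$, and let $L_0\subseteq X$ have all degrees even. There are a set $V'$ of $\Ot(m^2)$ new vertices, a simple graph $W$ on $V\cup V'$ with no edge inside $V$, and a list of boxes in $V\cup V'$, such that:
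\begin{enumerate}
\item[(a)] for every $L\subseteq X$ with the same degree vector as $L_0$, the graph $W+L$ is a sum of matchings, one of each box;
\item[(b)] there are $\Ot(m^2)$ boxes, each of size $\Ot(1)$; and
\item[(c)] each vertex of $V$ lies in $\Ot(m)$ boxes, and each vertex of $V'$ in $\Ot(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Cells.}
Each edge of $X$ gives two \emph{arcs}, so there are at most $m^2$ arcs. Choose $h:V\to[m]$ uniformly at random, and say that the arc $(u,v)$ lies in the \emph{cell} $(h(u),h(v))$. A given cell contains $\ell$ vertex-disjoint arcs with probability at most $1/\ell!$. The same bound holds for a given vertex having $\ell$ neighbours with a given value of $h$. Fix $h$ for which none of these events occurs. Then each cell contains at most $M=4\ell^2$ arcs. For each $i$, the edges of $X$ meeting $h^{-1}(i)$ cover at most $2mM$ vertices. Greedily choose vertices $a_i,b_i\in V$ outside this set, with all $2m$ of them distinct.

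\emph{Sites and links.}
We create \emph{sites} of three kinds, each with disjoint sets of left and right vertices.
\begin{itemize}
\item An arc $(u,v)$ in cell $(i,j)$ has left vertices $u,a_i$ and right vertices $v,b_j$.
\item A cell $(i,j)$ has left vertex $a_i$ and right vertex $b_j$.
\item A pair $(e,f)$ of edges of $E_m$ has left vertices $a_i$ for $i\in e$, and right vertices $b_j$ for $j\in f$.
\end{itemize}
A \emph{link} joins two sites, and has two \emph{terminals} belonging to both. For each $u$, link the arcs with tail $u$ along the edges of a copy of $E_{\deg_X(u)}$, with terminals $u,a_{h(u)}$. For each $v$, link the arcs with head $v$ in the same way, with terminals $v,b_{h(v)}$. Link each cell $(i,j)$ to the arcs it contains, and to the pairs $(e,f)$ with $i\in e$ and $j\in f$, with terminals $a_i,b_j$.

For a link with terminals $x,y$, add $4M$ paths from $x$ to $y$ with new inner vertices. They have length two if $x,y$ are on the same side, and length three otherwise. Add the inner vertices to both sites, so that the paths alternate sides. Split each path into two halves $P',P''$ by taking alternate edges, with $P'$ containing the edge at $x$. Writing $\ve_x$ for a unit vector, the degree vectors of the halves differ by
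$$\ve_x-\ve_y\ \text{ (length two)},\qquad \ve_x+\ve_y\ \text{ (length three)}.$$
Initially, each of the two sites holds $P'$ for $2M$ of the paths and $P''$ for the others. By exchanging halves, the sites can transfer up to $2M$ times this vector, in either direction, between their degree vectors.

\emph{Balancing.}
Fix an Eulerian orientation of $L_0$, and give each of its arcs to the corresponding site. Every site now holds a bipartite graph, whose degree vector we call its \emph{target}. Given $L$, take an Eulerian orientation of $L$ and distribute its arcs in place of those of $L_0$. We claim that exchanges can restore all targets.

Let $z$ be the indicator of the arcs of $L$ minus that of the arcs of $L_0$. It sums to zero over the arcs with any given tail, or any given head. The site of an arc $(u,v)$ in cell $(i,j)$ exceeds its target by
$$z_{uv}(\ve_u-\ve_{a_i})+z_{uv}(\ve_v-\ve_{b_j})+z_{uv}(\ve_{a_i}+\ve_{b_j}).$$
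The first terms are cancelled by a flow of norm at most $1$ among the arcs with tail $u$. The second terms are cancelled likewise. Pass the third terms to the cells. Cell $(i,j)$ then has excess $Z_{ij}(\ve_{a_i}+\ve_{b_j})$, where $Z$ has zero line sums and $\|Z\|\le M$. Write $Z=\partial C\partial^\top$ by Lemma~\ref{lem:pods}, and pass $C_{ef}\partial_{ie}\partial_{jf}(\ve_{a_i}+\ve_{b_j})$ from $(i,j)$ to $(e,f)$. This clears every cell, and $(e,f)$ receives
$$C_{ef}\sum_{i,j}\partial_{ie}\partial_{jf}(\ve_{a_i}+\ve_{b_j})=0.$$
The claim follows.

\emph{Padding.}
Consider one site, and let $k\ge1$ be the largest entry of its target. Add new isolated vertices to make its sides equal in size. The degrees on either side then fall short of $k$ by the same total $g$. Take $g$ disjoint copies of $K_{k,k}$ on new vertices and delete an edge from each. Join each end of a deleted edge to a deficient vertex of the site on the opposite side, so that all shortfalls are made up. These added edges do not depend on $L$. They turn any graph meeting the target into a $k$-regular bipartite graph, which is a sum of $k$ perfect matchings. List the two enlarged sides as a box $k$ times.

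Let $W$ consist of all the paths and all the padding. Then (a) holds. There are $O(m^2)$ sites, each with $\Ot(1)$ links. A vertex of $V$ lies in $\Ot(m)$ sites, and a new vertex in at most two. This gives (b) and (c).
\end{proof}

\subsection{Switches}

We next make copies of arbitrary $r$-regular graphs imitate a box. Let $A=\{a_1,\dots,a_k\}$ and $B=\{b_1,\dots,b_k\}$ be its sides. Take a prime $s$ with $\max(k,r)<s\le2\max(k,r)$, and consider the \emph{lines}
$$\Lambda_{ij}=\{(h,i+hj):h\in[r]\}\subseteq[r]\times\Z_s\qquad(i\in\Z_s,\ j\in[k]).$$
Replace the point $(1,0)$ by $b_j$ whenever it occurs in a line $\Lambda_{ij}$. Regard the other points as a set $Y$ of new vertices. Since $s$ is prime, we have the following properties.
\begin{enumerate}
\item[(S1)] For fixed $j$, the lines partition $Y\cup\{b_j\}$.
\item[(S2)] For fixed $i$, the lines are disjoint.
\item[(S3)] Lines with different indices share at most one vertex.
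\end{enumerate}
Suppose we have $s$ copies, indexed by $i$, such that $a_j$ has neighbourhood $\Lambda_{ij}$ in copy $i$. By (S1), their edges at $A$ are all the pairs in $A\times Y$, together with the matching $\{a_jb_j\}$. Applying one permutation of $A$ to all $s$ copies therefore replaces this matching by any other matching of the box, and changes nothing else in their sum.

\begin{ex}
For $r=k=2$ and $s=3$, write $y_i=(1,i)$ and $z_i=(2,i)$. The neighbourhoods are
$$\begin{array}{c|ccc}
 & i=0 & i=1 & i=2\\ \hline
a_1 & \{y_1,z_2\} & \{y_2,z_0\} & \{b_1,z_1\}\\
a_2 & \{y_2,z_1\} & \{b_2,z_2\} & \{y_1,z_0\}
\end{array}$$
Transposing $a_1,a_2$ in the three copies trades $a_1b_1+a_2b_2$ for $a_2b_1+a_1b_2$. No pair lies in two neighbourhoods, so the copies can be edge-disjoint even if they are triangle factors.
\end{ex}

\begin{prop}
\label{prop:inner}
There is an absolute integer constant $C_1\ge3$ with the following property. Let $\sqrt n\le m\le n/\ell^{C_1}$ be an integer, and let $1\le r\le\ell$. Let $L_0\subseteq X\subseteq H$ be graphs on $V$, where $L_0$ has even degrees, $X$ has maximum degree at most $m^2/n$, and $\overline H$ has maximum degree at most $m$. From any list of $\ell^{C_1}m$ $r$-regular graphs of order $n$, we can choose a sublist $\mathcal B$, and a graph $K\subseteq H-X$, such that $\mathcal B$ decomposes $K+L$ for every $L\subseteq X$ with the same degree vector as $L_0$.
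\end{prop}

\begin{proof}
The constants hidden in $\Ot$ below do not depend on $C_1$, which is chosen last. Apply Lemma~\ref{lem:boxes}, and give each box its own set $Y$ and lines. Form $W^+$ from $W$ by adding, for each box, all pairs in $A\times Y$ and all pairs within a line. By (S3), no pair is added twice. Every edge of $W^+$ has a new end, that is, an end outside $V$. There are $\Ot(m^2)$ new vertices, each of degree $\Ot(1)$, and the vertices of $V$ have degree $\Ot(m)$.

Fix $V$ pointwise, and map the new vertices into $V$ one at a time, subject to three rules. Edges of $W^+$ go to distinct edges of $H-X$. The map is injective on each set $A\cup B\cup Y$, and on the closed neighbourhood of each new vertex. No vertex receives more than $m$ new vertices. The image of $W^+$ then always has maximum degree $\Ot(m)$. So the three rules forbid $\Ot(m)$, $\Ot(1)$ and $\Ot(m^2)/m$ choices, respectively, and a choice is available when $C_1$ is large. From now on, $W$, $W^+$, the boxes and the lines stand for their images. Part (a) of Lemma~\ref{lem:boxes} remains true.

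For each box and each $i\in\Z_s$, call $A\cup\bigcup_j\Lambda_{ij}$ a \emph{request}. Each request has size $\Ot(1)$ and meets $\Ot(m)$ others, and their total size is $\Ot(m^2)$. We can therefore sort them greedily into $\Ot(m)$ groups, each consisting of disjoint requests of total size at most $n/\ell^5$. Assign one graph from the list to each group. These graphs form $\mathcal B$.

Each such graph has at least $n/\ell^4$ vertices at pairwise distance at least $4$. For every request in its group and every $j$, place one of these vertices on $a_j$, and its neighbours on $\Lambda_{ij}$. By (S2), this is an injection. An edge between placed vertices either lies within a line or joins $a_j$ to $\Lambda_{ij}$. Extend the copies in turn by Lemma~\ref{lem:extend}, avoiding $\overline H$, $X$, $W^+$ and the earlier copies. These have maximum degree $\Ot(m)\le n/(4\ell)$ in total.

The sum of the copies is $K_0$ plus one matching of each box, where $K_0$ is a simple subgraph of $H-X-W$. By permuting the sets $A$, we can change these matchings arbitrarily. The changes do not interfere, because the requests served by one copy are disjoint. Put $K=K_0+W$ and apply Lemma~\ref{lem:boxes}(a).
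\end{proof}

\subsection{The absorber}

To move an arbitrary leftover into $X$, we let $X$ contain a union of large cliques. Such a graph is sparse, but a vertex whose neighbours all lie in one of the cliques can move freely within it.

\begin{prop}
\label{prop:absorber}
There is an absolute constant $C\ge25$ with the following property. Let $H$ be a graph on $V$ such that $\overline H$ has maximum degree at most $n/\ell^C$, and let $1\le r\le\ell$. From any list of $\lfloor n/\ell^{25}\rfloor$ $r$-regular graphs of order $n$, we can choose a sublist $\mathcal A$, an integer $d\ge n/\ell^C$, and an $(r|\mathcal A|-d)$-regular graph $\Gamma\subseteq H$, such that $\mathcal A$ decomposes $\Gamma+L$ for every $d$-regular $L\subseteq H-\Gamma$.
\end{prop}

\begin{proof}
Put
$$m=\lfloor n/\ell^{C_1+26}\rfloor,\qquad q=\ell^{2C_1+53},\qquad k=\lfloor n/q^2\rfloor,$$
and define $C$ by $\ell^C=q^7$. Let $d$ be a multiple of $2r$ between $n/q^7$ and $2n/q^7$. Divide $V$ into $q^2$ \emph{parts} of size $k$ or $k+1$, arranged in a $q\times q$ array.

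To each pair of parts $P,P'$ in different rows and columns, assign $10\ell d$ graphs from the list. Let $\mathcal F$ be the list of all assigned graphs, so that $|\mathcal F|\le20\ell n/q^3$. However they are placed, their edges together with $\overline H$ form a graph of maximum degree at most $k/\ell^{10}$. At any moment, call the edges of this graph \emph{blocked}.

\emph{Initial copies.}
Consider a graph assigned to $P,P'$, and let $P''$ be the part in the row of $P$ and the column of $P'$. The graph has at least $n/\ell^6$ vertices at pairwise distance at least $6$. Place $|P|+|P'|$ of them on $P\cup P'$, and call these \emph{tenants}. For $s=\lfloor k/(4\ell)\rfloor$ others $x$, choose a neighbour $y$, and call $xy$ a \emph{spare edge}.

Place the ends of the spare edges, and all their neighbours, in $P''$. Place the neighbours of the tenants of $P$ in the row of $P$, and those of the tenants of $P'$ in the column of $P'$, in both cases outside $P''$. Each vertex has at least $k/2$ vacant positions, so we can do this greedily without using a blocked edge. Complete the copy by Lemma~\ref{lem:extend}. Treating the graphs in turn gives a packing of $\mathcal F$ into $H$.

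Let $X$ consist of these copies and all edges of $H$ within a row or a column. Pair up its vertices of odd degree. Greedily join each pair by a path of two further edges of $H$, using distinct middle vertices, and add these paths to $X$. Now $X$ has even degrees, all at most $4n/q\le m^2/n$. Let $X_0$ be the sum of $|\mathcal F|-d/r$ of the initial copies. It is regular of even degree $r|\mathcal F|-d$.

Apply Proposition~\ref{prop:inner} with $L_0=X-X_0$ and graphs from the rest of the list, to get $\mathcal B$ and $K$. Put $\mathcal A=\mathcal B\cup\mathcal F$ and $\Gamma=K+X$. Since $\Gamma=(K+L_0)+X_0$, it is regular of the stated degree.

\emph{Covering $L$.}
Let $L\subseteq H-\Gamma$ be $d$-regular. Each of its edges joins parts in different rows and columns. By K\H{o}nig's theorem, the edges between $P$ and $P'$ form $d$ matchings. Cut these into $10\ell d$ matchings of size at most $s/2$, and give one to each copy assigned to $P,P'$.

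We treat the edges $uv$ of $L$ in turn, with $u\in P$ and $v\in P'$. In the copy responsible for $uv$, the tenants $x',y'$ are still on $u,v$. They and their neighbours occupy a set $S$ of at most $2\ell+2$ vertices. Fewer than $s/2$ vertices are joined to $S$ by a blocked edge. So there is an unused spare edge $xy$ such that no blocked edge joins $S$ to the position of $x$, of $y$, or of any of their neighbours. Exchange the positions of $x$ and $x'$, and those of $y$ and $y'$.

The copy now contains $uv$. Each of its other new edges joins $S$ to $P''$ within a row or a column, and was not blocked. Thus the copies remain edge-disjoint, and use only edges of $X$ and the edges of $L$ treated so far.

In the end, $\mathcal F$ decomposes $L+X_1$ for some $X_1\subseteq X$, which must be regular of degree $r|\mathcal F|-d$. So $X-X_1$ has the same degree vector as $L_0$, and $\mathcal B$ decomposes $K+X-X_1$. Together they decompose $\Gamma+L$.
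\end{proof}

\subsection{Sufficiency}

We can now show that the degree condition suffices. The following result contains the lower bound in Theorem~\ref{thm:exact}.

\begin{thm}
\label{thm:main}
There are constants $c,C>0$ such that the following holds for large $n$. Let $H$ be a regular graph of order $n$ and degree at least $n-n/\ell^C$. Let $G_1,\dots,G_t$ be regular graphs of order $n$, whose degrees are at most $c\log n$ and sum to the degree of $H$. Suppose that the degrees exceeding $c\log n/\log\log n$ sum to at most $n/2$. Then $G_1,\dots,G_t$ decompose $H$.
\end{thm}

\begin{proof}
Take $C$ from Proposition~\ref{prop:absorber}, and $c=1/(300C)$. Discard any edgeless graphs. Some degree $r$ occurs at least $n/(2\ell^2)$ times, so Proposition~\ref{prop:absorber} gives $\mathcal A$, $d$ and $\Gamma$. The degree of $\Gamma$ is at most $n/\ell^{24}$. Hence $H-\Gamma$ is regular, say of degree $pn$, and is $(\ell^{-22},p,\Delta)$-typical for every $\Delta\le\ell$.

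Apply Corollary~\ref{cor:regular} twice to the graphs outside $\mathcal A$. First take $\Delta=\lfloor c\log n\rfloor$, and pack the graphs of degree above $c\log n/\log\log n$. The remaining density is at least $1/3$, which is admissible. Then take $\Delta=\lfloor c\log n/\log\log n\rfloor$, and pack the others. The remaining density is $d/n\ge\ell^{-C}$, which is admissible because $\ell^{2C\Delta}\le n^{1/100}$. The uncovered part $L$ of $H-\Gamma$ is $d$-regular, and $\mathcal A$ decomposes $\Gamma+L$.
\end{proof}

\noindent{\sc Remark.}
The bound $c\log n$ is best possible up to the value of $c$. Indeed, Proposition~\ref{prop:count} gives regular graphs of even degree at most $7\log n$, with degree sum at most $n/2$, that do not pack into $K_n$. The list can be completed with graphs of degree at most $2$.

\subsection{Noteworthy cases}

For copies of a single regular graph, signed and ordinary decompositions of $K_n$ exist under the same condition.

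\begin{cor}
Let $n$ be large, and let $G$ be $r$-regular of order $n$, where $1\le r\le c\log n/\log\log n$. The following are equivalent:
\begin{enumerate}
\item[(a)] $K_n$ decomposes into copies of $G$;
\item[(b)] $K_n$ is an integer linear combination of copies of $G$; and
\item[(c)] $r$ divides $n-1$.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (a) implies (b), and comparing degrees shows that (b) implies (c). Theorem~\ref{thm:main} shows that (c) implies (a).
\end{proof}

For instance, if $2k\le c\log n/\log\log n$, then $K_n$ decomposes into $k$th powers of Hamilton cycles exactly when $2k\mid n-1$. Also, every cubic graph of large order $n\equiv4\pmod 6$ decomposes $K_n$.

\section{Conclusion}
\label{sec:conclusion}

We have located the degree up to which arbitrary spanning graphs can be fitted together inside $K_n$. For packings that miss a fixed proportion of the edges, it has order $\log n$. For decompositions into regular graphs, it lies between $c\log n/\log\log n$ and $(2+o(1))\log n$. Table~\ref{table:results} compares these results with earlier ones.

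\begin{table}[htbp]
\begin{tabular}{llll}
\hline
graphs & maximum degree & conclusion & reference\\
\hline
arbitrary & $O(1)$ & approximate & \cite{KKOT}\\
bounded degeneracy & $cn/\log n$ & approximate & \cite{ABHP}\\
arbitrary & $c_\eps\log n$ & approximate & Theorem~\ref{thm:approx}\\
regular & $2$ & exact & \cite{GJKKO,KS}\\
regular, many small components & $O(1)$ & exact & \cite{EJ}\\
regular & $c\log n/\log\log n$ & exact & Theorem~\ref{thm:exact}\\
\hline
\end{tabular}
\medskip
\caption{Packing and decomposition results for spanning graphs in $K_n$}
\label{table:results}
\end{table}

We have not decided whether $\Delta^*(n)$ has order $\log n$. The factor $\log\log n$ enters at one place. Our absorber accepts a leftover of density $(\log n)^{-C}$, while Lemma~\ref{lem:one} requires $\Delta$ vertices to have common neighbours at that density. Section~\ref{sec:exact} otherwise works for all degrees up to $\log n$. So it would be enough to extend Corollary~\ref{cor:regular}, for almost complete hosts and without its typicality conclusion, to this leftover at degree $c\log n$.

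Another direction is to drop regularity in Theorem~\ref{thm:exact}. For copies of one graph, the local lattice of \cite{dVD} gives the arithmetic conditions. Further conditions can arise when some vertex degrees are rare, since there may be too few such vertices to correct the residue at every vertex of $K_n$.

\end{document}
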